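\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

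\title{Stably rational varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over every finite field, and over the reals, we construct a smooth projective 3-fold that is geometrically rational and stably rational, but not rational. The dimension is the least possible. Over every finite field we also produce examples of large dimension that are birationally solid, and in particular not ruled.
\end{abstract}

\section{Introduction}\label{sect:intro}

Varieties are geometrically integral, and rationality always refers to the ground field $k$. A variety $X$ is \emph{stably rational} if $X\times\PP^r$ is rational for some $r$, and \emph{geometrically rational} if $X_{\bar k}$ is rational. The Zariski problem asks whether stably rational varieties are rational. Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCTSS} gave two kinds of counterexamples, in characteristic different from 2. The first are geometrically rational surfaces, and need a Galois extension of $k$ with group $S_3$. The second are 3-folds that remain irrational over $\bar k$.

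Neither decides the problem for geometrically rational varieties over a finite field or over $\R$. Over these fields the answer is positive in dimension two: Colliot-Th\'el\`ene \cite{CT} proved that a stably rational surface is rational. We show that it is negative in dimension three, in every characteristic.

\begin{Thm*}[= Theorem \ref{thm:main}]
Let $k'/k$ be a separable quadratic field extension. There is a smooth projective 3-fold $X$ over $k$ such that $X\times\PP^7$ and $X_{k'}$ are rational, while $X$ is not.
\end{Thm*}

\begin{Cor*}[= Corollary \ref{cor:min}]
Let $k$ be a finite field or $\R$. The least dimension of a stably rational irrational variety over $k$ is three, and it is attained by a geometrically rational variety.
\end{Cor*}

We know of no earlier geometrically rational example over these fields. The proof joins two existing methods. One is the torsor construction of \cite{BCTSS}, which we carry out in a form valid in characteristic 2. The other is the Clemens--Griffiths obstruction over non-closed fields, due to Benoist and Wittenberg \cite{BW1,BW2}. Both apply to the same 3-fold once its discriminant curve is a triple cover of $\PP^1$ that becomes cyclic over $k'$.

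These 3-folds are conic bundles. One may ask whether a variety that is both stably and geometrically rational must at least carry some fibration of this sort. We use the following form of a notion of Abban and Okada \cite{AO}.

\begin{Def}\label{def:solid}
A variety $X$ with $\dim X\geq 2$ is \emph{birationally solid} if no normal projective model $Y$ of $X$ has a dominant morphism $Y\to S$ such that $0<\dim S<\dim Y$ and $-K_Y$ is $\Q$-Cartier and ample on the generic fibre.
\end{Def}

A solid variety is neither ruled nor birational to a strict Mori fibre space.

\begin{Thm}\label{thm:solid}
Over every finite field there are smooth projective varieties, of arbitrarily large dimension, that are geometrically rational, stably rational and birationally solid.
\end{Thm}

These varieties are quotients of tori whose character lattices are stably free modules over a totally definite quaternion order. That such modules need not be free was discovered by Swan \cite{Swan}, and Vign\'eras \cite{Vig} counted them with the mass formula. We construct the quotients in Section \ref{sect:cons} and prove their solidity in Section \ref{sect:pencils}, by an inequality of Noether--Fano type. For equivariant solidity of toric 3-folds, see \cite{CDK}.

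Our examples are not themselves tori. We do not settle the following case of the Zariski problem, which underlies torus-based cryptography \cite{RS}.

\begin{Conj}[Voskresenski\u{\i} \cite{Vos}]
A stably rational torus over a finite field is rational.
\end{Conj}

\section{Irrational 3-folds}\label{sect:main}

Here we prove Theorem \ref{thm:main} and Corollary \ref{cor:min}; the proof of Theorem \ref{thm:solid} is completed in Subsection \ref{sub:wrap}. A bar denotes the conjugation of a separable quadratic extension, so that $y\bar y$ is its norm form in two variables. We write $R_{L/K}$ for Weil restriction. In characteristic different from 2 the next lemma is in \cite{BCTSS}, with fewer extra variables.

\begin{Lem}\label{lem:stable}
Let $K$ be a field and $P\in K[x]$ a monic separable cubic with Galois group $S_3$. Let $K'/K$ be the quadratic extension inside its splitting field, and $S$ the surface $y\bar y=P(x)\neq 0$. Then $S\times\A^7$ is rational over $K$.
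\end{Lem}

\begin{proof}
Let $\theta$ be a root of $P$, let $E=K(\theta)$, and let $E'=E\otimes_K K'$ be the splitting field. Extend the bar $E$-linearly to $E'$, and write $\Nm\colon E'\to K'$ for the norm. Define
\begin{align*}
U&=\{\lambda\in R_{E'/K}\Gm \;:\; \lambda\bar\lambda\in\Gm\},\\
W&=\{(w,w_0)\in R_{E'/K}\Gm\times R_{K'/K}\Gm \;:\; w\bar w+\theta\, w_0\bar w_0\in\A^1\},
\end{align*}
where $\Gm\subset\A^1\subset R_{E/K}\A^1$ are the scalars. On $W$ put $v=w_0\bar w_0$ and $u=w\bar w+\theta v$. The formulas
\begin{equation*}
x=\frac uv,\qquad y=\frac{\Nm(w)}{w_0v}
\end{equation*}
define a morphism $W\to S$, since $y\bar y=\Nm(u-\theta v)/v^3=P(x)$. It is invariant under the action of $U$ given by
\begin{equation*}
\lambda\cdot(w,w_0)=\Big(\lambda w,\ \frac{\Nm(\lambda)}{\lambda\bar\lambda}\,w_0\Big).
\end{equation*}
Over a separable closure, $w$ has components $w_i,\bar w_i$ indexed by the three roots $\theta_i$ of $P$. Above a point of $S$ the coordinates $(w_1,w_2,w_3,v)\in\Gm^4$ are free, and they determine the others:
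\begin{equation*}
\bar w_i=\frac{v(x-\theta_i)}{w_i},\qquad w_0=\frac{w_1w_2w_3}{yv},\qquad \bar w_0=\frac v{w_0}.
\end{equation*}
The torus $U$ becomes $\Gm^4$ and acts on these four coordinates by translation. Hence $W\to S$ is a $U$-torsor.

Next, $W$ is rational. Write $w=a+b$ with $a\in K'$ and $b=b_1\theta+b_2\theta^2$, where $b_i\in K'$. The equations of $W$ say that
\begin{equation*}
a\bar b+\bar a b+b\bar b+\theta\,w_0\bar w_0=0\quad\text{in } E/(K\cdot 1).
\end{equation*}
These are two affine linear equations in the two coordinates of $a$. They have a unique solution wherever $1,w,\bar w$ are linearly independent. This holds on a dense open subset of $W$, because the determinant with rows $(1,\,w_i,\,v(x-\theta_i)/w_i)$ is not identically zero. So $(b_1,b_2,w_0)$ maps $W$ birationally onto $\A^6$.

Finally, $H^1(L,U)=0$ for every field $L\supset K$. Over $K'$ we have $U\cong R_{E'/K'}\Gm\times\Gm$. Over $E$ we have $E\otimes_KE=E\times E'$, and the norm from $E'\otimes_KE\cong E'\times E'\times E'$ to this algebra is
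$(\lambda_1,\lambda_2,\lambda_3)\mapsto(\lambda_1\bar\lambda_1,\lambda_2\lambda_3)$.
Thus $U_E\cong(R_{E'/E}\Gm)^2$. By Hilbert's Theorem 90 and corestriction, $H^1(L,U)$ is killed by both 2 and 3.

It follows that $W$ is birational to $S\times U$. The same vanishing, applied to the exact sequence
\begin{equation*}
1\longrightarrow U\longrightarrow R_{E'/K}\Gm\times\Gm\xrightarrow{\ (\lambda,\nu)\mapsto\lambda\bar\lambda/\nu\ } R_{E/K}\Gm\longrightarrow 1,
\end{equation*}
shows that $U\times\A^3$ is birational to $\A^7$. Therefore $S\times\A^7$ is birational to $W\times\A^3$.
\end{proof}

The following is the argument of \cite[Section 3]{BW1}. We include it in order to allow characteristic 2 and a disconnected discriminant.

\begin{Lem}\label{lem:jac}
Let $k'/k$ be a separable quadratic extension, $\Sigma$ a smooth projective rational surface over $k$, and $\mathcal L$ a line bundle on $\Sigma$. Let $s\in H^0(\Sigma,\mathcal L^{2})$ have smooth zero locus $\Delta$. Suppose that $\Delta$ consists of a geometrically connected non-hyperelliptic curve $C$ of genus at least 3, and possibly a copy of $\PP^1$. Then the conic bundle $X\to\Sigma$ given by $y\bar y=sz^2$ is a smooth projective 3-fold, rational over $k'$ but not over $k$.
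\end{Lem}

\begin{proof}
Over $k'$, the map $(y:\bar y:z)\mapsto(y:z)=(sz:\bar y)$ exhibits $X$ as the blowup of a $\PP^1$-bundle over $\Sigma$ along the curve $(y=s=0)\cong\Delta$. So $X$ is smooth and $X_{k'}$ is rational. To prove irrationality we may pass to the perfect closure of $k$.

We use the following results of \cite{BW1} and \cite[Section 3]{BW2}. A smooth projective geometrically rational 3-fold $X$ over a perfect field $k$ has an intermediate Jacobian $J$. It is a principally polarised abelian variety over $k$, and $J(\bar k)=\mathrm{CH}^2(X_{\bar k})_{\mathrm{alg}}$ as Galois modules. Blowing up a smooth curve adds the Jacobian of that curve as a polarised factor. If $X$ is rational, then $J$ is a polarised direct factor, over $k$, of the Jacobian of a smooth projective curve, which may be disconnected.

For $c\in C(\bar k)$ let $l_c=(y=0)$ and $\bar l_c=(\bar y=0)$ be the two lines above $c$. By the blowup formula, $\sum n_c\,c\mapsto\sum n_c\,l_c$ induces an isomorphism of polarised abelian varieties $\iota\colon\Jac(C)_{\bar k}\to J_{\bar k}$. The class of the fibre $l_c+\bar l_c$ does not depend on $c$, as $\Sigma$ is rational. A Galois automorphism $\sigma$ that is non-trivial on $k'$ sends $l_c$ to $\bar l_{\sigma c}$. Hence ${}^\sigma\iota=-\iota$.

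Suppose that $X$ is rational. Since $J$ is geometrically indecomposable, $J\cong\Jac(C')$ for a geometrically connected curve $C'$ over $k$. By the precise form of Torelli's theorem \cite{Serre}, $\iota=\pm\psi_*$ for an isomorphism $\psi\colon C_{\bar k}\to C'_{\bar k}$. The automorphism $\psi^{-1}\circ{}^\sigma\psi$ of $C_{\bar k}$ then acts as $-1$ on the Jacobian. This is impossible for a non-hyperelliptic curve.
\end{proof}

\begin{Thm}\label{thm:main}
Let $k'/k$ be a separable quadratic field extension. There is a smooth projective 3-fold $X$ over $k$ such that $X\times\PP^7$ and $X_{k'}$ are rational, while $X$ is not.
\end{Thm}

\begin{proof}
Let $S_3$ act on $\PP^1$ by permuting $0,1,\infty$. Twist the quotient map $\PP^1\to\PP^1/A_3$ by the homomorphism that sends the generator of $\mathrm{Gal}(k'/k)$ to a transposition. One of the three points stays rational, so the twist is a separable map $g\colon\PP^1\to\PP^1$ of degree 3. It is cyclic over $k'$, and its Galois closure is $k'(x)/k(g)$, with group $S_3$.

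The map $g$ has at most two ramification points, and it is totally ramified at each. As $\PP^1(k)$ has at least three points, we can choose coordinates so that $g(\infty)=\infty$ is not a branch point. After scaling, $g=g_1/g_0$ with $g_1$ a monic cubic and $\deg g_0=2$.

Let $f(t)=t^{2p}+t$ if $k$ has characteristic $p>0$. In characteristic zero let $f(t)=t^4+c$, where $c$ is not a branch point of $g$. In both cases $m=\deg f$ is even, $m\geq4$, and the branch loci of $f$ and $g$ are disjoint. Hence
\begin{equation*}
C\colon\ (g(x)=f(t))\subset\PP^1\times\PP^1
\end{equation*}
is a smooth curve of bidegree $(3,m)$. It is geometrically connected of genus $2(m-1)$. It is not hyperelliptic, since $\omega_C=\OO_C(1,m-2)$ is very ample.

Put $K=k(t)$ and $P=g_1(x)-f(t)g_0(x)\in K[x]$. The splitting field of $P$ is $k'(C)$, which has degree 6 over $K$ and contains $k'(t)$. By Lemma \ref{lem:stable}, the 3-fold $y\bar y=P(x,t)$ becomes rational over $k$ after multiplying by $\A^7$.

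Since $m$ is even, the divisor of $P$ on $\PP^1\times\PP^1$ is congruent modulo 2 to $C+L$, where $L=(x=\infty)$. These two smooth curves meet only at the rational point $(\infty,\infty)$. Blow up their common point repeatedly until they are disjoint, and call the resulting surface $\Sigma$. Every centre is a rational point of multiplicity 2 on the strict transform of $C+L$. So on $\Sigma$ the divisor of $P$ is $\Delta-2D$, where $\Delta$ is the disjoint union of the strict transforms of $C$ and $L$. Now apply Lemma \ref{lem:jac} with $\mathcal L=\OO_\Sigma(D)$ and $s=P$.
\end{proof}

\begin{Cor}\label{cor:min}
Let $k$ be a finite field or $\R$. The least dimension of a stably rational irrational variety over $k$ is three, and it is attained by a geometrically rational variety.
\end{Cor}

\begin{proof}
Stably rational curves are rational. A stably rational surface is geometrically rational by Castelnuovo's criterion, and its smooth projective models have rational points. By \cite{CT}, such a surface is rational if it is split by a cyclic extension, which is automatic here. Theorem \ref{thm:main} gives the rest.
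\end{proof}

\begin{Ex}
Lemmas \ref{lem:stable} and \ref{lem:jac} apply directly, with $K=k(t)$ and $\Sigma=\PP^2$, to
\begin{equation*}
u^2+v^2=x^3+t^4+1\quad\text{over }\R,\qquad\qquad u^2+uv+v^2=x^3+t^4+t\quad\text{over }\F_2.
\end{equation*}
In both cases $k'$ is generated by a cube root of unity, and the right-hand side defines a smooth plane quartic.
\end{Ex}

\section{Case Study: Torus quotients over a finite field}\label{sect:cons}

From now on $k=\F_q$ has characteristic $p$. We first attach a stably rational, geometrically rational variety to every stably free ideal of a certain order. We then show that some of these ideals have a numerical property, which will force solidity.

\subsection{Construction}

Let $\ell=2$ if $p\neq2$, and $\ell=3$ if $p=2$. Take $N=\ell^a$ with $N>q^2$, and let $\zeta$ be a primitive complex $N$-th root of unity. The field $F=\Q(\zeta+\zeta^{-1})$ has degree $d=\varphi(N)/2\geq N/4$. Consider the totally definite quaternion algebra over $F$, and the order in it, given by
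\begin{equation*}
B=\Q(\zeta)\oplus\Q(\zeta)j,\qquad \Lambda=\Z[\zeta]\oplus\Z[\zeta]j,\qquad j^2=-1,\quad j\zeta=\zeta^{-1}j .
\end{equation*}
Let $\Gamma=\langle\zeta,j\rangle\subset B^*$ and $H=\langle\zeta\rangle$. The group $\Gamma/H$ is generated by $j$ and has order 2 or 4. Let $k'/k$ be the extension of this degree, on which $H$ acts trivially and $j$ acts as the Frobenius.

Let $M\subset B$ be a non-zero finitely generated left $\Lambda$-module. It is a lattice of rank $n=4d$, and we set
\begin{equation*}
X_M=\Spec k'[M]^\Gamma,\qquad T=\Spec\bar k[M].
\end{equation*}
By Galois descent, $(X_M)_{\bar k}=T/H$. Equivalently, $X_M=T'/H'$, where $T'$ is the $k$-torus on whose character lattice $M$ the Frobenius acts as $j$, and $H'$ is the $k$-form of $H$ on which it acts by inversion. Since $B$ is a division algebra, the $\Gamma$-module $M_\Q$ is irreducible, and no element $g\neq1$ of $\Gamma$ has the eigenvalue 1 on it.

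The variety $X_M$ has a smooth projective model. Indeed, $T'$ has a smooth projective $H'$-equivariant compactification \cite{CTHS}. The quotient of this compactification has tame abelian quotient singularities, which admit a projective resolution over $k$ by \cite{Bergh}.

We call $M$ \emph{stably free} if $M\oplus\Lambda^s\cong\Lambda^{s+1}$ for some $s$.

\begin{Lem}\label{lem:geom}
If $M$ is stably free, then $X_M$ is geometrically rational.
\end{Lem}

\begin{proof}
A stably free module over a Dedekind domain is free, so $M\cong\Z[\zeta]^2$ as an $H$-module. The module $\Z[\zeta]$ is induced from the module $\Z[\zeta_\ell]$ over the subgroup of order $\ell$. The torus with character lattice $\Z[\zeta_\ell]$ is open in $\PP^{\ell-1}$, where that subgroup permutes the coordinates cyclically. As $\ell\neq p$, the complement of the hyperplane $\sum x_i=0$ is a linear representation. Hence $T$ is $H$-equivariantly birational to a linear representation of $H$. This representation is diagonalisable, so its quotient is toric.
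\end{proof}

\begin{Lem}\label{lem:stab}
If $M$ is stably free, then $X_M$ is stably rational.
\end{Lem}

\begin{proof}
The $\Gamma$-module $\Lambda$ is induced from the module $\Z[\zeta_\ell]$ over $\langle-1,\zeta_\ell\rangle$. So any torus with character lattice $\Lambda$, and Galois action through $\Gamma$, is a Weil restriction of a torus of dimension at most two. Tori of dimension at most two are rational \cite{Vos}, and so are their Weil restrictions. Thus any torus with character lattice $M$, and Galois action through $\Gamma$, is stably rational.

Let $V$ be a faithful representation of $H'$. The quotient $(T'\times V)/H'$ is generically a vector bundle over $X_M$. Its generic fibre over $V/H'$ is a torus of the kind just described. It is therefore enough to find one $V$ for which $V/H'$ is rational.

The group $H'$ is of multiplicative type. Its character group is $\Z/N$, with the Frobenius acting as $u=-q$. Let $\pi=\langle u\rangle\subset(\Z/N)^*$, and let $I$ be the kernel of the natural surjection $\Z[\pi]\to\Z/N$. This surjection embeds $H'$ in a quasi-trivial torus, which is open in a faithful representation $V$. Then $V/H'$ is birational to the torus with character lattice $I$.

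We check that $I$ is projective. The Sylow $\ell$-subgroup $\pi_\ell$ is generated by $u_1=u$ if $\ell=2$, and by $u_1=u^2$ if $\ell=3$. Let $r$ be its order. Since $u^2\not\equiv1 \pmod N$, the integer $u_1^r-1$ has $\ell$-adic valuation exactly $a$. So the norm $(u_1^r-1)/(u_1-1)$ generates the invariants of $\Z/N$, that is, $\widehat H^0(\pi_\ell,\Z/N)=0$. The Herbrand quotient of a finite module is 1, so $H^1(\pi_\ell,\Z/N)=0$ as well. Hence $\Z/N$ is cohomologically trivial and $I$ is projective.

By \cite[Theorem 2.6]{Len}, a torus whose character lattice $I$ is projective over a cyclic group $\pi$ is rational provided that $I\otimes_{\Z[\pi]}\Z[\zeta_e]$ is free for every divisor $e$ of $|\pi|$. Here $e$ is a power of $\ell$ or twice such a power, and this module is isomorphic to an ideal of $\Z[\zeta_e]$ containing $N$. There is only one prime of $\Z[\zeta_e]$ above $\ell$, and it is principal. So the ideal is principal.
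\end{proof}

\subsection{Wide lattices}

Write $M^\vee=\Hom(M,\Z)$.

\begin{Def}
The lattice $M$ is \emph{wide} if $\max_{g\in\Gamma}\langle gm,w\rangle\geq4$ for all non-zero $m\in M$ and $w\in M^\vee$.
\end{Def}

\begin{Lem}\label{lem:wide}
For all large $N=\ell^a$ there is a wide stably free lattice $M\subset B$.
\end{Lem}

\begin{proof}
Fix a maximal order $\OO\supset\Lambda$. Let $\mathcal S$ be the set of isomorphism classes of left $\OO$-ideals whose reduced norm is trivial in the narrow class group of $F$. By the local and global norm theorems, each class in $\mathcal S$ is represented by $\widehat\OO\alpha\cap B$ for a finite id\`ele $\alpha$ with $\Nrd\alpha=1$. This ideal is $\OO M$, where $M=\widehat\Lambda\alpha\cap B$. By Fr\"ohlich's description of the locally free class group \cite{Fro}, an id\`ele of reduced norm 1 defines a stably free module. So it suffices to show that fewer than $|\mathcal S|$ ideal classes have the form $\OO M$ with $M$ not wide.

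We start with a lower bound. Eichler's mass formula states that the left ideal classes $J$ of $\OO$, with right orders $\OO_J$, satisfy
\begin{equation*}
\sum_{J}\frac1{[\OO_J^*:\OO_F^*]}=\frac{2\,\zeta_F(2)\,h_F\,d_F^{3/2}}{(2\pi)^{2d}}\prod_{\mathfrak p\text{ ramified in }B}(\Nm\mathfrak p-1).
\end{equation*}
This mass is equally distributed among the fibres of the reduced norm over the narrow class group (see \cite{Vig,SV}). That group has order at most $2^dh_F$, so $|\mathcal S|\geq(8\pi^2)^{-d}d_F^{3/2}$. The discriminant of $\Q(\zeta)$ is at least $(N/2)^{2d}$ in absolute value, and the relative discriminant of $\Q(\zeta)/F$ has norm at most 4. Thus $d_F\geq\frac12(N/2)^d$, and
\begin{equation}\label{eq:many}
|\mathcal S|\geq c_1^{\,d}\,N^{3d/2}
\end{equation}
for an absolute constant $c_1>0$.

Now suppose that $M$ is not wide. Since $-1\in\Gamma$, there are non-zero $m,w$ with $|\langle gm,w\rangle|\leq3$ for all $g$. Consider the $\Gamma$-linear map
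\begin{equation*}
\psi\colon M\longrightarrow\Z[\Gamma]\longrightarrow\Lambda,\qquad m'\longmapsto\sum_{g\in\Gamma}\langle g^{-1}m',w\rangle\,g .
\end{equation*}
The first arrow is non-zero, hence injective. Its image lies in the simple factor of $\Q[\Gamma]$ that maps isomorphically onto $B$. So $\psi$ is injective, and $\OO M$ is isomorphic to the integral ideal $\OO\psi(M)$. This ideal contains $\beta=\psi(m)\neq0$, so its reduced norm divides $\Nrd\beta$.

We have $\beta=x+yj$, where $x$ and $y$ are combinations of $1,\zeta,\dots,\zeta^{N-1}$ with integer coefficients of absolute value at most 6. This leaves at most $13^{2N}\leq13^{8d}$ choices for $\beta$. By Parseval's identity, the $d$ conjugates of $\Nrd\beta=x\bar x+y\bar y$ have sum at most $36N^2$. Hence
\begin{equation*}
\Nm_{F/\Q}(\Nrd\beta)\leq(36N^2/d)^d\leq(144N)^d .
\end{equation*}
Every prime of $F$, apart from the one above $\ell$, has norm congruent to $\pm1$ modulo $N$, and so at least $N-1$. For large $N$, at most $2d$ primes therefore divide $\Nrd\beta$.

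At most $1+\Nm\mathfrak p+\dots+\Nm\mathfrak p^i$ integral left ideals have reduced norm $\mathfrak p^i$, so at most $4\Nm\mathfrak p^e$ have reduced norm dividing $\mathfrak p^e$. Altogether, the lattices that are not wide account for at most
\begin{equation*}
13^{8d}\cdot4^{2d}\cdot(144N)^d=c_2^{\,d}\,N^d
\end{equation*}
classes. For large $N$ this is less than the bound \eqref{eq:many}.
\end{proof}

\section{Pencils and the Cartier Operator}\label{sect:pencils}

We show that if $M$ is wide, then every pencil on a model of $X_M$ is large compared with the anticanonical class.

Let $\Omega=d\log x_1\wedge\dots\wedge d\log x_n$, where $x_1,\dots,x_n$ are the characters of $T$ given by a basis of $M$. For a normalised divisorial valuation $v$ of $\bar k(T)$ put $A(v)=1+\ord_v\Omega$, and set $A(\lambda v)=\lambda A(v)$ for rational $\lambda>0$. For a non-zero Laurent polynomial $f$, let $v_0(f)$ be the least value of $v$ on the monomials of $f$.

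The next lemma bounds singularities by means of the Frobenius, following the idea of Fedder \cite{Fed} and Hara--Watanabe \cite{HW}.

\begin{Lem}\label{lem:cartier}
Let $\Pi\subset M_\R$ be a polytope and $c>0$. Suppose that $c'(\Pi-\Pi)\cap M=\{0\}$ for all $0\leq c'<c$. If $f\neq0$ has its exponents in $\Pi$, then every divisorial valuation $v$ satisfies
\begin{equation*}
0\leq c\,\big(v(f)-v_0(f)\big)\leq A(v).
\end{equation*}
\end{Lem}

\begin{proof}
The first inequality is clear. For the second we may assume that $v$ is normalised. Choose a vertex $m$ of the Newton polytope of $f$ with $v(x^m)=v_0(f)$. Let $Q=p^i$, and let $b$ be the largest integer less than $cQ$. The Laurent polynomial $(x^{-m}f)^b$ has a non-zero constant term. Its exponents lie in $b(\Pi-\Pi)$, so none of the others belongs to $QM$.

The iterated Cartier operator $\mathcal C^i$ sends $x^u\Omega$ to $x^{u/Q}\Omega$ if $u\in QM$, and to zero otherwise. Hence $\mathcal C^i\big((x^{-m}f)^b\,\Omega\big)$ is a non-zero constant multiple of $\Omega$. The same formula, in local coordinates along the divisor of $v$, gives $1+\ord_v(\mathcal C^i\eta)\geq(1+\ord_v\eta)/Q$ for every rational top form $\eta$. Therefore
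\begin{equation*}
A(v)\geq\frac{b\,\big(v(f)-v_0(f)\big)+A(v)}{Q}.
\end{equation*}
Let $i$ tend to infinity.
\end{proof}

\begin{Thm}\label{thm:NF}
Let $M$ be wide and let $Y$ be a normal projective model of $X_M$ over $k$. Let $D$ be the polar divisor of a non-constant function $\phi\in k(Y)$. Then $2K_Y+D$ is $\Q$-linearly equivalent to an effective $\Q$-divisor on $Y_{\bar k}$.
\end{Thm}

We first reduce the theorem to an inequality between valuations. Write $\phi=f_1/f_0$ with $f_0,f_1$ coprime in $k'[M]$. As $\phi$ is $\Gamma$-invariant, each $g\in\Gamma$ multiplies $f_0$ and $f_1$ by the same unit. Put $\gamma=|\Gamma|$. Then
\begin{equation*}
\Phi_i=\prod_{g\in\Gamma}g(f_i)=\varepsilon f_i^{\,\gamma}\qquad(i=0,1)
\end{equation*}
are coprime and $\Gamma$-invariant, where $\varepsilon$ is a unit.

Let $\Pi$ be the convex hull of the exponents of $\Phi_0$ and $\Phi_1$. It is $\Gamma$-invariant, so $\Pi-\Pi=2\Pi$. Since $\phi$ is not constant, $\gamma^{-1}(\Pi-\Pi)$ contains a non-zero element of $M$. By irreducibility $\Pi$ has full dimension, and we define
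\begin{equation*}
h=\min_{0\neq w\in M^\vee}\ \max_{m\in\Pi}\ \langle m,w\rangle>0 .
\end{equation*}
If $2c'\Pi$ contains a non-zero element of $M$, then it contains its $\Gamma$-orbit, and wideness gives $2c'h\geq4$. Hence $h\geq2\gamma$, and Lemma \ref{lem:cartier} applies to $\Pi$ with $c=2/h$.

Let $E$ be a prime divisor on $Y_{\bar k}$. Extend $\ord_E$ to a valuation $v$ of $\bar k(T)$, with value group $\frac1e\Z$. The order of $H$ is prime to $p$, so the extension is tame and its inertia group $H_v$ has order $e$. The form $\Omega$ is $H$-invariant, since $\zeta$ has determinant 1 on $M$. It therefore descends to $Y_{\bar k}$, and tameness gives $\ord_E\Omega=A(v)-1$.

Define $w\in M^\vee_\Q$ by $\langle m,w\rangle=v(x^m)$, and put $\nu_E=\min\{v(\Phi_0),v(\Phi_1)\}$. Lemma \ref{lem:cartier}, applied to whichever $\Phi_i$ has the smaller $v_0$, gives
\begin{equation}\label{eq:basic}
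\nu_E\leq\min_{m\in\Pi}\langle m,w\rangle+\frac h2\,A(v).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\nu_E\leq h\,\big(A(v)-1\big).
\end{equation}

\subsection{Case I: Centre at infinity}

Suppose that $w\neq0$. The group $H_v$ fixes $w$, so it is trivial and $w\in M^\vee$. The first term on the right of \eqref{eq:basic} is then at most $-h$. Since $A(v)\geq0$, this proves \eqref{eq:claim}.

\subsection{Case II: Centre on the torus}

Suppose that $w=0$. Then $v$ has a centre $Z$ on $T$, which $H_v$ fixes pointwise. Each non-trivial element of $H$ has only finitely many fixed points on $T$.

If $Z$ is a divisor, then $e=1$ and $A(v)=1$. Also $\nu_E=0$, because $\Phi_0$ and $\Phi_1$ are coprime. So \eqref{eq:claim} holds.

Otherwise, by \eqref{eq:basic}, it is enough to prove that $A(v)\geq2$. If $e=1$, this holds because $T$ is smooth and $\Omega$ generates its canonical bundle. If $e>1$, then $Z$ is a closed point. Choose local coordinates $t_1,\dots,t_n$ at $Z$ that are eigenfunctions for a generator of $H_v$. The characteristic polynomial of this generator on the cotangent space is the reduction of a power of the $e$-th cyclotomic polynomial, and $n$ is even. So the coordinates can be grouped into $n/2$ pairs with mutually inverse eigenvalues. The product of each pair is $H_v$-invariant and vanishes at $Z$, so its value is a positive integer. Now $\Omega$ is a unit times $t_1\cdots t_n\,d\log t_1\wedge\dots\wedge d\log t_n$, and the logarithmic form has at most a simple pole along any divisor. Thus
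\begin{equation*}
A(v)\geq\sum_{i=1}^n v(t_i)\geq\frac n2\geq2 .
\end{equation*}

\subsection{End of the proofs}\label{sub:wrap}

\begin{proof}[Proof of Theorem \ref{thm:NF}]
Summing over the prime divisors of $Y_{\bar k}$, we have $K_Y\sim\sum(\ord_E\Omega)\,E$. The polar divisor of $\phi^\gamma=\Phi_1/\Phi_0$ is
\begin{equation*}
\gamma D=\operatorname{div}(\Phi_0)-\sum\nu_E\,E\sim-\sum\nu_E\,E .
\end{equation*}
By \eqref{eq:claim},
\begin{equation*}
K_Y+\frac\gamma h\,D\sim_\Q\sum\Big(\ord_E\Omega-\frac{\nu_E}h\Big)E\geq0 .
\end{equation*}
The result follows, since $\gamma/h\leq1/2$ and $D$ is effective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solid}]
For large $N$, take $M$ as in Lemma \ref{lem:wide}, and let $X$ be a smooth projective model of $X_M$. It has dimension $2\varphi(N)$. By Lemmas \ref{lem:geom} and \ref{lem:stab} it is geometrically rational and stably rational.

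Suppose that $Y\to S$ is as in Definition \ref{def:solid}, and let $\phi$ be the pullback of a non-constant rational function on $S$. Its polar divisor does not meet the generic fibre. By Theorem \ref{thm:NF} and flat base change from $k$ to $\bar k$, a positive multiple of $K_Y$ has a non-zero section on the generic fibre. But this fibre is projective of positive dimension, and $-K_Y$ is ample on it. This contradiction shows that $X$ is solid.
\end{proof}

\end{document}
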